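\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{Canonical dimensions of exceptional and spinor groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, over any field, the canonical dimension of a split simply
connected simple group of rank at most $7$ is the largest of its canonical
$p$-dimensions. In particular, it equals $8$ for types $F_4$ and $E_6$, and
$17$ for type $E_7$. The same equality holds for $\Spin_d$ when $d+2$ or $d+3$
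is a power of $2$. For $E_8$ we show that the canonical dimension lies between
$60$ and $64$.
\end{abstract}

The canonical dimension $\cd(G)$ of an algebraic group $G$ over a field $k$
goes back to Berhuy and Reichstein \cite{BR}. For split semisimple $G$ it can
be defined as follows (see \cite[\S1]{Me} for the comparison with other
definitions). It is the least integer $d$ such that, for every $G$-torsor $E$
over every field $F\supset k$, each splitting field $K/F$ of $E$ contains a
splitting field of transcendence degree at most $d$ over $F$.
If extensions of degree prime to $p$ are disregarded, one obtains the
canonical $p$-dimension of Karpenko and Merkurjev \cite{KM}, and
\begin{equation}\label{lower}
\cd(G)\ge \max_p\, \cd_p(G).
\end{equation}
The right-hand side is known for all split simple groups. The classical ones
are treated in \cite[\S8]{KM}. For example, if $2^r$ is the least power of $2$
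with $2^r\ge m$, then
\begin{equation}\label{spin2}
\cd_2(\Spin_{2m-1})=\cd_2(\Spin_{2m})=\tfrac12 m(m-1)-2^r+1 .
\end{equation}
Zainoulline \cite[Theorem~1]{Za} expressed $\cd_p(G)$, for an odd torsion prime
$p$, through the rank $n$, the number $N$ of positive roots and the degrees
$d_{i,p}$ of the basic invariants modulo $p$ studied by Kac \cite{Kc}:
\begin{equation}\label{degrees}
\cd_p(G)=N+n-(d_{1,p}+\dots+d_{n,p}).
\end{equation}
He also found all the values for exceptional groups \cite[Corollary~5]{Za}.
The maximum in \eqref{lower} is $8$ for $F_4$ and $E_6^{sc}$ and $16$ for
$E_6^{ad}$, attained at $p=3$. It is $17$ for $E_7^{sc}$, $18$ for $E_7^{ad}$
and $60$ for $E_8$, attained at $p=2$.

Much less is known about $\cd(G)$ itself. Karpenko proved that
$\cd(\Spin_{2m})\le\frac12(m-1)(m-2)$, and that
$\cd(\Spin_d)=\cd_2(\Spin_d)$ if $d$ or $d+1$ is a power of $2$ \cite{Ka06} or
if $d\le16$ \cite{Ka08}. This equality is conjectured for all $d$.
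Colliot-Th\'el\`ene, Karpenko and Merkurjev \cite{CKM} showed that
$\cd(\PGL_6)=3$, so that \eqref{lower} can be strict. Among the exceptional
groups, to our knowledge, only the value $\cd(G_2)=3$ has been determined.
The best upper bounds for the others come from Schubert calculus. They are
$17$, $37$, $86$ for $E_6^{sc}$, $E_7^{sc}$, $E_8$, due to Devyatov \cite{De},
and $13$, $22$, $42$ for $F_4$, $E_6^{ad}$, $E_7^{ad}$, due to Zainoulline
\cite{Za21}.

Our aim is to pass from the $p$-local formula \eqref{degrees} to the canonical
dimension itself. We determine it for every simply connected exceptional group
except $E_8$, and for a new infinite family of spinor groups which begins with
$\Spin_{29}$ and $\Spin_{30}$. For the three remaining exceptional groups we
obtain only bounds (Theorem~\ref{rest}).

\begin{thm}\label{main}
Let $G$ be a split simply connected simple group over an arbitrary field.
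Assume that $G$ has rank at most $7$, or that $G=\Spin_d$ where $d+2$ or $d+3$
is a power of $2$. Then
$$
\cd(G)=\max_p\,\cd_p(G).
$$
In particular, $\cd(F_4)=\cd(E_6^{sc})=8$ is given by formula \eqref{degrees}
with $p=3$, and $\cd(E_7^{sc})=17$.
\end{thm}

The proof rests on five lemmas. We fix a split maximal torus $T\subset G$ and
number the simple roots $\alpha_i$, the simple reflections $s_i$ and the
fundamental weights $\omega_i$ as in Bourbaki. We write $P_i$ for the standard
maximal parabolic subgroup attached to $\alpha_i$, and $L_i$ for the
\emph{derived subgroup} of its Levi subgroup. Cohomology is taken in the flat
topology. We shall often use the following observation. If
$H^1(K,H)\to H^1(K,G)$ has trivial kernel for all $K/k$, then an $H$-torsor
and the induced $G$-torsor have the same splitting fields, and so
$\cd(H)\le\cd(G)$.

The first lemma is a version for vector bundles of Karpenko's method
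\cite{Ka06,Ka08}, which is applied to divisors in \cite{De,Za21}. In
\cite{Ka06,De,Za21} the required rational point comes from an intersection
number equal to one. We shall construct it by linear algebra.

\begin{lem}\label{slice}
Let $G$ be split semisimple, let $V_1,\dots,V_t$ be finite-dimensional
$G$-modules, and let $M_j\subset V_j$ be $P_i$-submodules. Suppose that for
every field $K/k$ and all linear forms $\varphi_j$ on $V_j\otimes K$ there is
$g\in G(K)$ such that $\varphi_j\circ g$ is zero on $M_j$ for every $j$. Then
$$
\cd(G)\le \dim G/P_i-\sum_{j=1}^t\dim M_j+\cd(L_i).
$$
\end{lem}

\begin{proof}
Let $E$ be a $G$-torsor over $F$. By Lang's theorem we may assume that $F$ is
infinite. Put $X=E/P_i$ and $c=\sum\dim M_j$. The twist $V_j^E$ of $V_j$ by $E$
is an $F$-vector space, and $M_j$ defines a subbundle $\mathcal M_j$ of the
trivial bundle $X\times V_j^E$. Let $A=\bigoplus_j(V_j^E)^*$. The variety
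$$
\{(x,(\varphi_j))\in X\times A \mid
\varphi_j \text{ is zero on } \mathcal M_{j,x}\text{ for all } j\}
$$
is a vector bundle over $X$, of total dimension $\dim X+\dim A-c$. Hence its
fibre $Y\subset X$ over a general $F$-point of $A$ has dimension at most
$\dim X-c$.

Let $K/F$ split $E$. After trivializing $E_K$, the hypothesis gives a $K$-point
of $Y$. The residue field $F'\subset K$ of its image has transcendence degree
at most $\dim X-c$ over $F$, and $E_{F'}$ is induced from a $P_i$-torsor.

Let $L$ be the Levi subgroup of $P_i$. Over any field $K'/k$ the map
$H^1(K',L)\to H^1(K',P_i)$ is bijective. The map $H^1(K',P_i)\to H^1(K',G)$ has
trivial kernel, because $G(K')$ is transitive on $(G/P_i)(K')$. Finally,
$H^1(K',L_i)\to H^1(K',L)$ is surjective with trivial kernel, because $L/L_i$
is a split torus and $T(K')$ maps onto its group of $K'$-points. So $E_{F'}$ is
induced from an $L_i$-torsor with the same splitting fields. Therefore $K$
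contains a splitting field of transcendence degree at most $\cd(L_i)$
over $F'$.
\end{proof}

The second lemma is classical; it is part of Kronecker's theory of pencils.

\begin{lem}\label{kron}
Any two alternating forms $\psi_1,\psi_2$ on a vector space of dimension
$2r+1$ have a common totally isotropic subspace of dimension $r+1$.
\end{lem}

\begin{proof}
The case $r=0$ is clear. Let $r>0$. Since the dimension is odd, the radical of
$\psi_1$ contains a vector $u\ne0$. Choose a subspace $H\ni u$ of dimension
$2r$ with $\psi_2(u,H)=0$. Both forms descend to $H/\langle u\rangle$, where by
induction they have a common totally isotropic subspace of dimension $r$. Take
its preimage.
\end{proof}

We now describe how the hypothesis of Lemma~\ref{slice} will be checked. Let
$G$ be simply connected and simply laced. Let $V=V(\omega)$ be the irreducible
module of highest weight $\omega$, where $\omega$ is minuscule or is the
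highest root. The nonzero weights of $V$ have multiplicity one. For a set
$\Theta$ of simple roots, denote by $G_\Theta\subset G$ the corresponding
semisimple subgroup and by $W_\Theta$ its Weyl group.

Suppose that a weight $\mu$ of $V$ does not lie in $\zz\Theta$. Then the
weights of $V$ in $\mu+\zz\Theta$ take only the values $0,\pm1$ on the coroots
of $G_\Theta$. Hence they form a single $W_\Theta$-orbit, and their weight
spaces span an irreducible minuscule $G_\Theta$-module. \emph{All orbits used
below are of this kind.} If $G_\Theta$ is a product of special linear groups,
this module is a tensor product of exterior powers of the standard modules, in
any characteristic. If $\mu=\omega$ and $G_\Theta=L_i$, it is a
$P_i$-submodule of $V$.

Let finitely many linear forms on such modules be given over $K$. A
\emph{move} replaces each form $\varphi$ by $\varphi\circ g$, with the same
$g\in G(K)$ for all of them. It is a \emph{$\Theta$-move} if
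$g\in G_\Theta(K)$. We say that $\varphi$ \emph{vanishes at} $\mu$ if it is
zero on the weight space $V_\mu$. If $G_\Theta=\SL_r$, a $\Theta$-move amounts
to replacing the basis of weight vectors of the standard module by an
arbitrary basis, since rescaling basis vectors does not affect vanishing. The
following two rules are immediate.
\begin{itemize}
\item[(A)] If a form vanishes on a union of $W_\Theta$-orbits, it still does so
after any $\Theta$-move.
\item[(B)] If $G_\Theta=\SL_r$ and an orbit spans the standard module or its
dual, then any $r-1$ forms can be made to vanish at a prescribed weight of this
orbit by a $\Theta$-move.
\end{itemize}

Parts (i) and (ii) of the next lemma are known \cite{Ka06,Ka08}. Part (iii)
lowers the bound of \cite{Ka06} by one.

\begin{lem}\label{spin}
For $m\ge4$ we have
\begin{itemize}
\item[(i)] $\cd(\Spin_{2m-1})\le\cd(\Spin_{2m})$;
\item[(ii)] $\cd(\Spin_{2m})\le m-1+\cd(\Spin_{2m-2})$;
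\item[(iii)] $\cd(\Spin_{2m})\le\frac12m(m-3)$ if $m$ is odd.
\end{itemize}
\end{lem}

\begin{proof}
(i) The maximal orthogonal Grassmannian of $\Spin_{2m-1}$ is equivariantly
isomorphic to $\Spin_{2m}/P_m$ (see \cite[\S85]{EKM}). For both groups the Levi
subgroup has derived subgroup of the form $\SL_r$. So, for both groups, a
torsor is trivial exactly when the twisted Grassmannian has a rational point.
Hence $H^1(K,\Spin_{2m-1})\to H^1(K,\Spin_{2m})$ has trivial kernel.

(ii) Put $\Theta=\{\alpha_1,\dots,\alpha_{m-1}\}$, so that $G_\Theta=\SL_m$. By
(B), any $m-1$ forms on the vector representation can be made to vanish at the
highest weight. Apply Lemma~\ref{slice} to $P_1$, for which $\dim G/P_1=2m-2$
and $L_1=\Spin_{2m-2}$.

(iii) Take one form on the half-spin module $V(\omega_m)$. Write
$\mu_{ij}=\omega_m-\varepsilon_i-\varepsilon_j$ in the usual coordinates. An
$\{\alpha_m\}$-move makes the form vanish at $\omega_m$, by (B). The weight
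$\omega_m$ is fixed by $W_\Theta$, and the weights $\mu_{ij}$ span the exterior
square of an $m$-dimensional $G_\Theta$-module. An alternating form in an odd
number of variables has a nonzero radical. So a $\Theta$-move makes our form
vanish also at $\mu_{1m},\dots,\mu_{m-1,m}$. Together with $\omega_m$, these
weights form the orbit of $\omega_m$ under the Weyl group of $L_{m-1}=\SL_m$.
Lemma~\ref{slice} for $P_{m-1}$ gives the bound $\frac12m(m-1)-m$.
\end{proof}

Now let $G$ be simply connected of type $E_n$, $5\le n\le8$. Here $E_5=D_5$ is
numbered as a subdiagram of $E_6$. Let $V=V(\omega_n)$, a module of dimension
$16$, $27$, $56$ or $248$. We label some of its weights in the way one labels
lines on a del Pezzo surface \cite{Ma}:
$$
a_n=\omega_n,\qquad a_i=a_{i+1}-\alpha_{i+1}\ \ (2\le i<n),\qquad
a_1=a_2-\alpha_1,
$$
$$
b_{ij}=\omega_2-a_i-a_j\qquad(1\le i<j\le n).
$$
The reflections $s_1,s_3,s_4,\dots,s_n$ act on the subscripts as the
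transpositions $(1\,2),(2\,3),(3\,4),\dots,(n-1\ n)$. The value of $a_i$ on
$\alpha_2^\vee$ is $1$ for $i\le3$ and $0$ for $i>3$, and
$\alpha_2=a_1+a_2+a_3-\omega_2$. It follows that
\begin{equation}\label{s2}
\begin{gathered}
s_2 \text{ interchanges }\ a_1\leftrightarrow b_{23},\quad
a_2\leftrightarrow b_{13},\quad a_3\leftrightarrow b_{12},\\
s_2 \text{ fixes } a_j \text{ and } b_{ij} \text{ for } i\le3<j.
\end{gathered}
\end{equation}

Put $\Sigma=\{\alpha_1,\alpha_3,\dots,\alpha_n\}$, so that
$G_\Sigma=L_2=\SL_n$. The weights $a_i$ span an $n$-dimensional
$P_2$-submodule $M\subset V$. Let $U=(M\otimes K)^*$, with the basis
$u_1,\dots,u_n$ dual to the weight vectors. The weights $b_{ij}$ span an
$\SL_n$-module isomorphic to $\Lambda^2U$. Thus a linear form $\varphi$ on
$V\otimes K$ determines a vector $v\in U$ and an alternating form $\psi$ on
$U$. It vanishes at $a_i$ if and only if the $i$-th coordinate of $v$ is zero,
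and at $b_{ij}$ if and only if $\psi(u_i,u_j)=0$.

\begin{lem}\label{top}
Let $5\le n\le8$ and $m\le\min(3,n-4)$. Any $m$ linear forms on $V\otimes K$
can be moved so that all of them vanish at $a_1,\dots,a_n$.
\end{lem}

\begin{proof}
We use induction on $m$, starting from $m=0$. Let $(v_l,\psi_l)$ be the pair
determined by the form $\varphi_l$. We may assume that $v_1=\dots=v_{m-1}=0$
and $v_m\ne0$. The subspace
$$
R=\{u\in U\mid \psi_l(v_m,u)=0 \text{ for } l=1,\dots,m\}
$$
contains $v_m$ and has dimension at least $n-m\ge4$. The forms
$\psi_1,\dots,\psi_{m-1}$ descend to $R/Kv_m$, and there are at most two of
them. By Lemma~\ref{kron}, applied to a $3$-dimensional subspace of $R/Kv_m$,
they have a common totally isotropic plane. Choose a basis of $U$ in which
$u_1=v_m$ and $u_2,u_3\in R$ lift a basis of this plane. After the
corresponding $\Sigma$-move,
\begin{itemize}
\item $\varphi_1,\dots,\varphi_{m-1}$ vanish at
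$a_1,\dots,a_n,\ b_{12},b_{13},b_{23}$;
\item $\varphi_m$ vanishes at $a_2,\dots,a_n,\ b_{12},b_{13}$.
\end{itemize}
Both sets are stable under $s_2$, by \eqref{s2}. Rule (B) for the orbit
$\{a_1,b_{23}\}$ gives an $\{\alpha_2\}$-move after which $\varphi_m$ vanishes
at $a_1$. By (A), nothing that was achieved before is lost.
\end{proof}

The last lemma is the main step for $E_7$.

\begin{lem}\label{seven}
Let $n=7$. Any two linear forms on $V\otimes K$ can be moved so that both
vanish at the twelve weights $a_2,\dots,a_7,\ b_{12},\dots,b_{17}$.
\end{lem}

\begin{proof}
By Lemma~\ref{top} we may assume that both forms vanish at all the $a_i$. We
make four more moves. The stability of each set of weights below is read off
from \eqref{s2} and from the action of the other reflections on subscripts.

\smallskip\noindent\emph{Step 1.}
By Lemma~\ref{kron} with $r=3$, the two alternating forms on $U$ have a common
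totally isotropic subspace of dimension $4$. After a $\Sigma$-move both linear
forms vanish on
$$
I_1=\{a_1,\dots,a_7\}\cup\{b_{ij}\mid i<j\le4\}.
$$

\smallskip\noindent\emph{Step 2.}
The set $I_1$ is stable under $W_\Theta$ for
$\Theta=\{\alpha_1,\alpha_3,\alpha_4,\alpha_2\}\cup\{\alpha_6,\alpha_7\}$, and
$G_\Theta=\SL_5\times\SL_3$. The weight $b_{15}$ takes the value $1$ on
$\alpha_1^\vee$ and $\alpha_6^\vee$, and $0$ on the other simple coroots of
$G_\Theta$. Hence its orbit spans a tensor product $X\otimes Y$ of standard
modules. These have bases $x_1,\dots,x_5$ and $y_5,y_6,y_7$ such that
$x_i\otimes y_j$ has weight $b_{ij}$ for $i\le4$. Our linear forms restrict to
bilinear forms $B_1,B_2$ on $X\times Y$.

The linear map
$$
Y\oplus Y\to X^*,\qquad (y,y')\mapsto B_1(\cdot,y)+B_2(\cdot,y')
$$
has a nonzero element $(y,y')$ in its kernel, since $6>5$. Let $Y_0\subset Y$
be a plane containing $y$ and $y'$. The image of $Y_0\oplus Y_0$ has dimension
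at most $3$, so it annihilates a plane $X_0\subset X$. Then $B_1$ and $B_2$ are
zero on $X_0\times Y_0$. After a $\Theta$-move we have
$X_0=\langle x_1,x_2\rangle$ and $Y_0=\langle y_5,y_6\rangle$. Both forms now
vanish on $I_1$ and at $b_{15},b_{16},b_{25},b_{26}$. In particular, they
vanish on
$$
I_2=\{a_1,\dots,a_7,\ b_{12}\}\cup\{b_{ij}\mid i\le2,\ 3\le j\le6\}.
$$

\smallskip\noindent\emph{Step 3.}
The set $I_2$ is stable under $W_\Theta$ for
$\Theta=\{\alpha_6,\alpha_5,\alpha_4,\alpha_2\}$. In this order these roots
form a chain of type $A_4$. The weight $b_{34}$ takes the value $1$ on
$\alpha_5^\vee$ and $0$ on the other three simple coroots. Hence its orbit
spans the exterior square of the standard module
$\langle z_1,\dots,z_5\rangle$. The vectors $z_1\wedge z_2$, $z_1\wedge z_3$,
$z_2\wedge z_3$ have the weights
$$
b_{34},\qquad b_{34}-\alpha_5=b_{35},\qquad b_{35}-\alpha_6=b_{36}.
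$$
By Lemma~\ref{kron} with $r=2$, a $\Theta$-move makes both forms vanish at
these three weights. They then vanish on
$$
I_3=\{a_1,\dots,a_7\}\cup\{b_{ij}\mid i\le3,\ i<j\le6\}.
$$

\smallskip\noindent\emph{Step 4.}
The set $I_3$ is stable under $W_\Theta$ for $\Theta=\{\alpha_1,\alpha_3\}$.
By rule (B) for the orbit $\{b_{17},b_{27},b_{37}\}$, a $\Theta$-move makes
both forms vanish at $b_{17}$. The other eleven weights of the statement lie
in $I_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{lower} only upper bounds are needed. For types $A$ and $C$ all
torsors are trivial. For $G_2$ one has $\cd=\cd_2=3$ (see \cite[\S8.5]{KM} and
\cite{Za21}).

\smallskip\noindent\emph{Spinor groups.}
For $d\le6$ the group $\Spin_d$ is a product of groups of types $A$ and $C$. If
$m=2^r-1\ge7$, then \eqref{spin2} equals $\frac12m(m-3)$. So
Lemma~\ref{spin}(i) and (iii) settle the cases $d=2^{r+1}-3$ and
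$d=2^{r+1}-2$.

The cases $d\le16$ are due to Karpenko \cite{Ka08}. We reprove them over any
field, because the value for $\Spin_{12}$ is needed below. Let $n=5$, and take
one form $\varphi$ on $V$ and two forms on $V(\omega_2)$. By Lemma~\ref{top} we
may assume that $\varphi$ vanishes at all the $a_i$. Choose a basis of $U$ with
$u_1$ in the radical of $\psi$ and with $u_3,u_4$ orthogonal to $u_2$. Then
$\varphi$ vanishes on
$$
\{a_5\}\cup\{a_4,a_3,b_{12}\}\cup\{a_2,b_{13},b_{14}\}\cup
\{a_1,b_{23},b_{24}\},
$$
which is a union of $W_\Theta$-orbits for $\Theta=\{\alpha_2,\alpha_4\}$. By
(B), a $\Theta$-move makes the other two forms vanish at $\omega_2$. Apply
Lemma~\ref{slice} to $P_2$, to $M\subset V$ and to two copies of the highest
weight line of $V(\omega_2)$. This gives $\cd(\Spin_{10})\le10-5-2=3$.
Together with Lemma~\ref{spin}, we obtain the bounds $3,3,8,14,21$ for
$\Spin_{2m-1}$ and $\Spin_{2m}$ with $m=4,5,6,7,8$. They agree with
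\eqref{spin2}.

\smallskip\noindent\emph{Type $E_6$.}
Take two forms on $V$ and one form on $V(\omega_2)$. By Lemma~\ref{top} we may
assume that the first two vanish at all the $a_i$. Apply Lemma~\ref{kron} to a
$5$-dimensional subspace of $U$. After a $\Sigma$-move these two forms vanish
on the $s_2$-stable set $\{a_1,\dots,a_6,b_{12},b_{13},b_{23}\}$. By (B), an
$\{\alpha_2\}$-move makes the third form vanish at $\omega_2$. We have
$\dim G/P_2=21$ and $L_2=\SL_6$, so Lemma~\ref{slice} gives
$$
\cd(E_6^{sc})\le21-2\cdot6-1=8.
$$

\smallskip\noindent\emph{Type $F_4$.}
Let $J_0$ be the split Albert algebra. Its automorphism group $F_4$ is
contained in $E_6^{sc}$, which preserves the cubic norm of $J_0$. An
$F_4$-torsor over $K$ corresponds to an Albert algebra $J$. If the induced
$E_6^{sc}$-torsor is trivial, then the norms of $J$ and $J_0$ are isometric.
So $J$ is isomorphic to an isotope of $J_0$. Over a field, every isotope of the
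split Albert algebra is split (see \cite{GPR} for these facts in arbitrary
characteristic). Hence $H^1(K,F_4)\to H^1(K,E_6^{sc})$ has trivial kernel, and
$\cd(F_4)\le8$.

\smallskip\noindent\emph{Type $E_7$.}
By \eqref{s2}, the twelve weights of Lemma~\ref{seven} form the orbit of
$\omega_7$ under $s_2,\dots,s_7$. So they span a $P_1$-submodule of $V$. We
have $\dim G/P_1=33$ and $L_1=\Spin_{12}$. Lemma~\ref{slice} gives
$$
\cd(E_7^{sc})\le33-2\cdot12+8=17. \qedhere
$$
\end{proof}

\begin{rem}
The example $\cd(\PGL_6)=3=\cd_2(\PGL_6)+\cd_3(\PGL_6)$ of \cite{CKM} shows
that Theorem~\ref{main} fails for groups which are not simply connected. In
that example the contributions of the two primes add up. For $F_4$ one has
$\cd_2=3$ and $\cd_3=8$, and the prime $2$ adds nothing: every splitting field
of an Albert algebra contains one of transcendence degree at most $8$.
\end{rem}

The same lemmas apply to the exceptional groups not covered by
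Theorem~\ref{main}.

\begin{thm}\label{rest}
Over an arbitrary field the split groups satisfy
$$
\cd(E_8)\le64,\qquad \cd(E_6^{ad})\le18,\qquad \cd(E_7^{ad})\le24.
$$
\end{thm}

\begin{proof}
For $E_8$, take ten forms on $V$. By Lemma~\ref{top} we may assume that three
of them vanish at $a_1,\dots,a_8$. By (B), a $\Sigma$-move makes the other
seven vanish at $a_8$. So all ten vanish at the highest weight. We have
$\dim G/P_8=57$ and $L_8=E_7^{sc}$. Lemma~\ref{slice} and Theorem~\ref{main}
give $\cd(E_8)\le57-10+17=64$.

For $E_6^{ad}$, take five forms on $V(\omega_2)$. This is a module for the
adjoint group, and we move the forms by elements of $E_6^{sc}(K)$. An
$\{\alpha_2\}$-move makes the first form vanish at $\omega_2$. This weight is
fixed by $W_\Sigma$, and the $W_\Sigma$-orbit of $\omega_2-\alpha_2$ spans the
third exterior power of the standard module $\langle z_1,\dots,z_6\rangle$ of
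$\SL_6$. The first form restricts to an alternating trilinear form $\tau$. The
form $\tau(z_1,\cdot,\cdot)$ on the $5$-dimensional quotient by $z_1$ has a
nonzero radical. So after a $\Sigma$-move we have $\tau(z_1,z_2,z_j)=0$ for
$j=3,\dots,6$. The first form now vanishes at
$$
\omega_2,\quad \omega_2-\alpha_2,\quad \omega_2-\alpha_2-\alpha_4,\quad\dots,
\quad \omega_2-\alpha_2-\alpha_4-\alpha_5-\alpha_6 .
$$
These five weights form a $W_\Theta$-orbit for
$\Theta=\{\alpha_2,\alpha_4,\alpha_5,\alpha_6\}$. By (B), a $\Theta$-move makes
the other four forms vanish at $\omega_2$. Lemma~\ref{slice} gives
$\cd(E_6^{ad})\le21-5+\cd(L_2)$.

Since $\omega_2$ lies in the root lattice, the centre of $E_6^{sc}$ is
contained in $\SL_6$, and so in the adjoint group $L_2=\SL_6/\mu_3$. An
$L_2$-torsor is trivial exactly when its class in $H^2(F,\mu_3)$ is. This is
the class of an algebra of degree $6$ and exponent dividing $3$, hence of index
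dividing $3$. So the torsor has the same splitting fields as a Severi--Brauer
variety of dimension at most $2$. Thus $\cd(L_2)\le2$ and
$\cd(E_6^{ad})\le18$.

Finally, let $E$ be an $E_7^{ad}$-torsor over $F$ with a splitting field $K$.
Its class in $H^2(F,\mu_2)$ is the class of an algebra of degree $56$ and
exponent dividing $2$, hence of index dividing $8$. The Severi--Brauer variety
of the underlying division algebra has a $K$-point. So the class vanishes over
a subfield $F'\subset K$ of transcendence degree at most $7$ over $F$, and
$E_{F'}$ is induced from an $E_7^{sc}$-torsor. The centre of $E_7^{sc}$ lies in
a split torus, so $H^1(K',E_7^{sc})\to H^1(K',E_7^{ad})$ has trivial kernel for
every field $K'/k$. The two torsors therefore have the same splitting fields,
and $\cd(E_7^{ad})\le7+17=24$.
\end{proof}

\begin{cor}
Over an arbitrary field, the canonical dimensions of the following split groups
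are as shown. The last column gives the upper bounds of \cite{Ka06,De,Za21}.
\begin{center}
\begin{tabular}{l|c|c}
$G$ & $\cd(G)$ & earlier bound\\
\hline
$F_4$ & $8$ & $13$\\
$E_6^{sc}$ & $8$ & $17$\\
$E_7^{sc}$ & $17$ & $37$\\
$\Spin_{2m-1},\ \Spin_{2m}$ \ $(m=2^r-1\ge15)$ & $\frac12m(m-3)$ &
$\frac12m(m-3)+1$\\
$E_6^{ad}$ & between $16$ and $18$ & $22$\\
$E_7^{ad}$ & between $18$ and $24$ & $42$\\
$E_8$ & between $60$ and $64$ & $86$
\end{tabular}
\end{center}
\end{cor}

\begin{proof}
Combine Theorems~\ref{main} and~\ref{rest} with \eqref{lower}, \eqref{spin2}
and \cite[Corollary~5]{Za}.
\end{proof}

\begin{rem}
It is natural to ask whether \eqref{lower} is an equality for every split
simply connected simple group. We have not settled this. The cases left open by
Theorem~\ref{main} and \cite{Ka06} are $E_8$ and the groups $\Spin_d$, $d\ge17$,
for which none of $d,d+1,d+2,d+3$ is a power of $2$. For $\Spin_{17}$,
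Lemma~\ref{spin} gives the upper bound $27$, while $\cd_2=21$. For $E_8$ it
would be enough to prove Lemma~\ref{top} with $n=8$ and $m=4$, since
Lemma~\ref{slice} for $P_2$ would then give $\cd(E_8)\le92-4\cdot8=60$. Our
argument stops there, because three alternating forms on a $3$-dimensional
space need not have a common totally isotropic plane.
\end{rem}

\end{document}
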